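# Unconditional soliton decomposition and a sharp logarithmic law for the damped Klein–Gordon equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing damped Klein–Gordon equation in every dimension, for every energy-subcritical power, without symmetry. We prove that every forward global solution is bounded in the energy space, and that every sequence of times tending to infinity has a subsequence along which the solution splits into stationary solutions. We then show that these solitons lie in the ball of radius $(\frac{N-1}{2}+o(1))\log t$, where $N$ is the limiting energy divided by the ground state energy. The constant is sharp, and the solitons may be arbitrary excited states. For odd integer powers we also obtain soliton resolution with fixed profiles, for all times, up to three times the ground state energy.

## 1. Introduction

We consider real-valued solutions of

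$$u_{tt}+2\alpha u_t-\Delta u+u=f(u),\qquad f(u)=|u|^{p-1}u,\qquad x\in\mathbb R^d. \tag{1}$$

Throughout the paper,

$$\alpha>0,\qquad d\ge1,\qquad p>1,\qquad (d-2)p<d+2 .$$

Write $\vec u=(u,u_t)$, $\mathcal H=H^1\times L^2$, $F(u)=|u|^{p+1}/(p+1)$, and

$$S(v)=\tfrac12\|v\|_{H^1}^2-\int F(v),\qquad E(t)=S(u(t))+\tfrac12\|u_t(t)\|_2^2 .$$

A solution is *global* if it exists for all $t\ge0$. A *bound state* is a nonzero $q\in H^1$ with $S'(q)=-\Delta q+q-f(q)=0$. It satisfies

$$\|q\|_{H^1}^2=\|q\|_{p+1}^{p+1}=c_pS(q),\qquad c_p=\frac{2(p+1)}{p-1}. \tag{2}$$

Let $Q>0$ be the radial ground state and $E_0=S(Q)>0$. We use two classical facts [BL, GNN, Kw].

- The bound states that do not change sign are the translates of $\pm Q$.
- If $v\neq0$ and $\|v\|_{H^1}^2=\|v\|_{p+1}^{p+1}$, then $S(v)\ge E_0$, with equality only for translates of $\pm Q$.

**Definition.** A *decomposition* of a global solution $u$ consists of times $t_n\to\infty$, an integer $J\ge0$, bound states $q_1,\dots,q_J$ (the *profiles*), and points $z_{j,n}\in\mathbb R^d$ such that

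$$\Big\|u(t_n)-\sum_{j=1}^Jq_j(\cdot-z_{j,n})\Big\|_{H^1}\to0,\qquad |z_{i,n}-z_{j,n}|\to\infty\quad(i\ne j).$$

We write $E_j=S(q_j)$ for $1\le j\le J$.

### Previous results

*Decomposition.* Feireisl [Fe] obtained decompositions of bounded global solutions under restrictions on $d$ and $p$. Li and Zhao [LZ] treated all subcritical $p$ for $d\le4$. Their theorem is a trichotomy: a solution blows up, or is global and unbounded, or admits a decomposition along a subsequence of every sequence $t_n\to\infty$.

*Boundedness.* Cazenave's method [Ca] excludes unbounded global solutions when $d\le2$ or $p\le d/(d-2)$. Burq, Raugel and Schlag [BRS] excluded them for radial data and $d\le 6$, and proved that radial global solutions converge. For nonradial data and $p>d/(d-2)$, Côte and Yuan [CY, §1.2] record boundedness as unknown, even for solutions that approach a single soliton along a sequence of times. The recent account in [I4] still states the decomposition for bounded solutions only.

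*Positions and fixed profiles.* Côte, Martel and Yuan [CMY] described all global solutions for $d=1$, $p>2$. For $2\le d\le5$ and $p>2$, the motion of the solitons is known for two ground states [CMYZ] and for three or four ground states [I1, I2, I3]. Côte and Du [CD] constructed symmetric and collinear examples with arbitrarily many ground states. Côte and Yuan [CY] proved convergence when some decomposition has a single profile that is either nondegenerate, or has one extra kernel direction with a nonzero cubic term. I know of no logarithmic bound on the positions for general global solutions when $d\ge2$.

### New results

The first theorem removes both the unbounded alternative and the restriction on the dimension from [LZ].

**Theorem 1.** *Every global solution of (1) is bounded in $\mathcal H$. More precisely, $E(t)$ decreases to a limit $E_\infty\ge0$, and as $t\to\infty$,*

$$\|u_t(t)\|_2\to0,\qquad \|S'(u(t))\|_{H^{-1}}\to0,\qquad \|u(t)\|_{H^1}^2\to c_pE_\infty. \tag{3}$$

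*Every sequence $t_n\to\infty$ has a subsequence along which $u$ has a decomposition. Every decomposition satisfies $\sum_jE_j=E_\infty$, and hence $J\le E_\infty/E_0$.*

The second theorem locates the solitons. It assumes nothing about their number, signs, geometry or nondegeneracy, and no decay of the data beyond finite energy.

**Theorem 2.** *Let $u$ be global with $E_\infty>0$. Let $m\ge E_0$ be the infimum of the energies of all profiles of all decompositions of $u$. For every decomposition and every $A\subset\{1,\dots,J\}$, with $E_A=\sum_{j\in A}E_j$,*

$$\limsup_{n\to\infty}\frac1{\log t_n}\Big|\sum_{j\in A}E_j\,z_{j,n}\Big|\le\frac{E_A(E_\infty-E_A)}{2m}. \tag{4}$$

*In particular, put $N=E_\infty/E_0$. Then $\limsup_n|z_{j,n}|/\log t_n\le\frac{N-1}2$ for each $j$, and for every $c>\frac{N-1}2$,*

$$\lim_{t\to\infty}\int_{|x|>c\log t}\big(u_t^2+|\nabla u|^2+u^2\big)\,dx=0. \tag{5}$$

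**Sharpness.** Let $d\le5$, $p>2$, and let $N\ge2$ be an integer. By [CMY] for $d=1$ and [CD] for $d\geq2$, there is a solution asymptotic to $N$ collinear ground states of alternating signs, at positions

$$\Big(k-\frac{N+1}2\Big)\Big(\log t-\frac{d-1}2\log\log t\Big)+O(1),\qquad k=1,\dots,N.$$

If $A$ consists of the last $k$ solitons, both sides of (4) equal $E_0k(N-k)/2$. For this solution, (5) fails whenever $c<\frac{N-1}2$.

The third theorem gives convergence for all times, with no condition on the kernel of the linearized operator. Its odd-power statements include the cubic equation in dimensions two and three.

**Theorem 3.** *Let $u$ be global.*

*(a) If $p$ is an odd integer and some decomposition has $J=1$, then $\vec u(t)\to(q_1(\cdot-z),0)$ in $\mathcal H$ for some $z\in\mathbb R^d$.*

*(b) Suppose that $E_\infty\le2E_0$, or that $p$ is an odd integer and $E_\infty\le3E_0$. Then there are $J\ge0$, fixed bound states $q_j$ and points $z_j(t)$ such that, as $t\to\infty$,*

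$$\Big\|\vec u(t)-\sum_{j=1}^J\big(q_j(\cdot-z_j(t)),0\big)\Big\|_{\mathcal H}\to0,\qquad|z_i(t)-z_j(t)|\to\infty\quad(i\neq j).$$

At higher energies, I do not prove that the profiles are independent of the sequence of times in general.

**Methods.** Theorem 1 combines Levine's concavity argument [Le], used for (1) in [BRS, CMY], with a time-averaging lemma and an intermediate value argument of the kind Fila [Fi] used for parabolic equations. Theorem 2 rests on the main new idea of the paper, a maximum principle for a half-space moment of the energy. Theorem 3(a) adapts the Łojasiewicz–Simon method of Haraux and Jendoubi [HJ].

## 2. Local theory

Define

$$\varrho=|\nabla u|^2+u^2,\qquad \mathcal E=\tfrac12(u_t^2+\varrho)-F(u),\qquad \Theta=(\partial_1u)^2+\tfrac12(u_t^2-\varrho)+F(u).$$

The next lemma is standard. We include a proof because the Cauchy theory in [BRS] is stated for $d\le6$.

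**Lemma 4.** *All data in $\mathcal H$ generate a maximal solution $\vec u\in C([0,T_+);\mathcal H)$. It is unique, for $d\ge3$ among solutions lying locally in time in the space $X$ below. For each $M$ there are $\tau(M)>0$ and $C(M)$ such that $\|\vec u(t_0)\|_{\mathcal H}\le M$ implies $t_0+\tau<T_+$ and $\|\vec u\|_{\mathcal H}\le C(M)$ on $[t_0,t_0+\tau]$.*

*For every bounded Lipschitz function $g=g(x_1)$,*

$$\frac d{dt}\int g\,\mathcal E=-\int g'u_t\partial_1u-2\alpha\int g\,u_t^2, \tag{6}$$

$$\Big(\frac d{dt}+2\alpha\Big)\int g\,u_t\partial_1u=-\int g'\,\Theta, \tag{7}$$

$$\frac d{dt}\int g\,(uu_t+\alpha u^2)=\int g\,\big(u_t^2-\varrho+|u|^{p+1}\big)-\int g'u\,\partial_1u. \tag{8}$$

*Proof.* If $d\le2$, the map $f:H^1\to L^2$ is Lipschitz on bounded sets. The first assertions then follow by contraction in $C_t\mathcal H$.

Let $d\ge3$, $a=\frac{2(d+1)}{d-1}$ and $r=\frac{2(d+1)}{d-2}$. On $[0,\tau]$, with $\tau\le1$, set

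$$\|v\|_X=\|\vec v\|_{L^\infty\mathcal H}+\|v\|_{L^r_{t,x}}+\|v\|_{L^aB^{1/2}_{a,2}}+\|v_t\|_{L^aB^{-1/2}_{a,2}},$$

$$\|v\|_{X_0}=\|\vec v\|_{L^\infty(H^{1/2}\times H^{-1/2})}+\|v\|_{L^a_{t,x}}.$$

The Strichartz estimates for $v_{tt}-\Delta v+v=G_1+G_2$ (see [GV, IMN]) state that

$$\|v\|_X\lesssim\|\vec v(0)\|_{\mathcal H}+\|G_1\|_{L^1L^2}+\|G_2\|_{L^{a'}B^{1/2}_{a',2}},$$

$$\|v\|_{X_0}\lesssim\|\vec v(0)\|_{H^{1/2}\times H^{-1/2}}+\|G_1\|_{L^1H^{-1/2}}+\|G_2\|_{L^{a'}_{t,x}}.$$

Moreover $\vec v\in C_t\mathcal H$ when the first right side is finite. In particular, the solutions in [BRS, LZ], for which $f(u)\in L^1_{\rm loc}L^2$, lie locally in $X$.

Let $\beta=\max(p-1,\frac4{d+1})$ and $\mu=\beta(d+1)/2$, so that $2\le\mu<r$. Using a cutoff equal to one near zero, write $f=f_1+f_2$, where $f_1(0)=f_2(0)=0$, $f_1$ is Lipschitz, and $|f_2'(s)|\lesssim|s|^\beta$. Since $1/a'=1/a+2/(d+1)$, Hölder's inequality and the description of Besov norms by differences give

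$$\|f_2(u)\|_{L^{a'}B^{1/2}_{a',2}}\lesssim\|u\|_{L^\mu_{t,x}}^\beta\|u\|_X,$$

$$\|f_2(u)-f_2(v)\|_{L^{a'}_{t,x}}\lesssim\big(\|u\|_{L^\mu_{t,x}}+\|v\|_{L^\mu_{t,x}}\big)^\beta\|u-v\|_{L^a_{t,x}}.$$

Interpolation between $L^2_{t,x}$ and $L^r_{t,x}$ gives $\|u\|_{L^\mu_{t,x}}\le\tau^\gamma\|u\|_X$ for some $\gamma>0$.

Take $G_1=f_1(u)-2\alpha u_t$ and $G_2=f_2(u)$. For small $\tau(M)$, the Duhamel map preserves a ball of radius $CM$ in $X$ and contracts the $X_0$ distance. The ball is complete for that distance, by weak compactness. This gives existence and the bound. The difference estimate gives uniqueness.

Identity (8) follows by testing (1) against $gu\in H^1$. For (6) and (7), first let $g$ be smooth with bounded derivatives. Let $P_\varepsilon$ be a spatial mollifier. The function $u_\varepsilon=P_\varepsilon u$ solves (1) with the extra source $R_\varepsilon=P_\varepsilon f(u)-f(u_\varepsilon)$. It therefore satisfies the time-integrated identities with errors $\iint gR_\varepsilon\,\partial u_\varepsilon$, where $\partial=\partial_t$ or $\partial_1$.

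If $d\le2$, then $R_\varepsilon\to0$ in $L^1L^2$. If $d\ge3$, the same holds for the part coming from $f_1$. The part coming from $f_2$ is bounded in $L^{a'}B^{1/2}_{a',2}$ and tends to zero in $L^{a'}_{t,x}$, so it tends weakly to zero in the former space. Meanwhile $g\,\partial u_\varepsilon$ converges strongly in the dual space $L^aB^{-1/2}_{a,2}$. Thus the errors tend to zero.

Mollifying $g$ gives the general case. The right sides are continuous in $t$, so the identities hold pointwise. ∎

Taking $g=1$ in (6) gives $E'=-2\alpha\|u_t\|_2^2$. We will also use the following consequence of subcriticality and the Gagliardo–Nirenberg inequality. For sequences bounded in $H^1$,

$$\|v_n-\tilde v_n\|_2\to0\quad\Longrightarrow\quad\|v_n-\tilde v_n\|_{p+1}+\|f(v_n)-f(\tilde v_n)\|_{H^{-1}}\to0. \tag{9}$$

## 3. Proof of Theorem 1

Let $u$ be global.

**Lemma 5.** *We have $\int_0^\infty\|u_t\|_2^2\,dt<\infty$ and $\liminf_{t\to\infty}\|\vec u(t)\|_{\mathcal H}<\infty$.*

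*Proof.* Set

$$I(t)=\tfrac12\|u(t)\|_2^2+\alpha\int_0^t\|u\|_2^2,\qquad D(t)=\|u_t(t)\|_2^2+2\alpha\int_0^t\|u_t\|_2^2.$$

It suffices to show that $D+\|u\|_{H^1}^2$ does not tend to infinity. We have

$$I'-\alpha\|u(0)\|_2^2=\int uu_t+2\alpha\int_0^t\!\!\int uu_t ,$$

so Cauchy–Schwarz gives $(I'-\alpha\|u(0)\|_2^2)^2\le2ID$. By (8) and the energy identity,

$$I''=\tfrac{p+3}2\|u_t\|_2^2+\tfrac{p-1}2\|u\|_{H^1}^2-(p+1)E(t)\ge2D+\tfrac{p-1}2\big(D+\|u\|_{H^1}^2\big)-(p+1)E(0).$$

Suppose that $D+\|u\|_{H^1}^2\to\infty$. Then $I'\to\infty$, and eventually $I''\ge(2+\frac{p-1}4)D$. Hence $II''\ge(1+\gamma)(I')^2$ for large $t$, with $\gamma=\frac{p-1}{16}$. So $I^{-\gamma}$ is positive, concave and strictly decreasing on a half-line, which is impossible. ∎

In particular, $E_\infty=\lim E(t)$ is finite.

**Lemma 6.** *If $t_n\to\infty$ and $\vec u(t_n)$ is bounded in $\mathcal H$, then the three limits in (3) hold along $t_n$.*

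*Proof.* Put $u_n=u(t_n)$, $U_n(s)=u(t_n+s)$ and $\lambda_n=\|u_n\|_{p+1}^{p+1}$. By Lemma 4, the $\vec U_n$ are uniformly bounded in $\mathcal H$ on a fixed interval $[0,\tau]$. By Lemma 5,

$$\int_0^\tau\|\partial_sU_n\|_2^2\,ds\to0. \tag{10}$$

Thus $\sup_s\|U_n(s)-u_n\|_2\to0$. By (9) and the convergence of the energy, uniformly in $s\in[0,\tau]$,

$$\|U_n(s)\|_{p+1}^{p+1}=\lambda_n+o(1),\qquad\|\vec U_n(s)\|_{\mathcal H}^2=2E_\infty+\tfrac2{p+1}\lambda_n+o(1). \tag{11}$$

Fix $\chi\in C_c^\infty(0,\tau)$ with $\chi\ge0$ and $\int\chi=1$. Test the equation against $\chi U_n$ and integrate by parts in $s$. By (10), all terms containing $\partial_sU_n$ tend to zero, so

$$\int\chi\,\|U_n\|_{H^1}^2\,ds=\lambda_n+o(1). \tag{12}$$

Together, (10)–(12) give $\lambda_n=2E_\infty+\frac2{p+1}\lambda_n+o(1)$. Therefore $\lambda_n\to\lambda:=c_pE_\infty$. Taking $s=0$ in (11), we also get $\|\vec u(t_n)\|_{\mathcal H}^2\to\lambda$.

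Now let $v_n=\int\chi U_n\,ds$. By Jensen's inequality and (12), $\|v_n\|_{H^1}^2\le\lambda+o(1)$. Averaging the equation and using (9) and (10),

$$(1-\Delta)v_n=\int\chi f(U_n)\,ds+\int(\chi'-2\alpha\chi)\,\partial_sU_n\,ds=f(u_n)+o_{H^{-1}}(1). \tag{13}$$

Pairing with $u_n$ gives $(v_n,u_n)_{H^1}\to\lambda$. Consequently

$$\|u_n-v_n\|_{H^1}^2+\|u_t(t_n)\|_2^2=\|\vec u(t_n)\|_{\mathcal H}^2-2(u_n,v_n)_{H^1}+\|v_n\|_{H^1}^2\le o(1).$$

So $u_t(t_n)\to0$ in $L^2$ and $\|u_n\|_{H^1}^2\to\lambda$. Finally, (13) gives $S'(u_n)\to0$ in $H^{-1}$. ∎

**Boundedness.** Lemmas 5 and 6 show that $E_\infty\ge0$. Choose $M$ larger than both $\sqrt{c_pE_\infty}$ and $\liminf_{t\to\infty}\|\vec u(t)\|_{\mathcal H}$. If $\vec u$ were unbounded, continuity would give times $t_n\to\infty$ with $\|\vec u(t_n)\|_{\mathcal H}=M$. Lemma 6 would then give $M^2=c_pE_\infty$, a contradiction. So $\vec u$ is bounded. Lemma 6 now applies to every sequence $t_n\to\infty$, and (3) follows.

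**Decomposition.** For any $t_n\to\infty$, the functions $u_n=u(t_n)$ form a bounded Palais–Smale sequence for $S$. We recall the classical splitting argument. It uses Lions' lemma [Li]: a bounded sequence in $H^1$ that does not tend to zero in $L^{p+1}$ has, after translations and extraction, a nonzero weak limit. By Rellich's theorem, every nonzero weak limit of translates of $u_n$ is a bound state.

Suppose we have found $k\ge0$ bound states with $u_n(\cdot+z_{j,n})\rightharpoonup q_j$ and mutually diverging centers. Put $r_n=u_n-\sum_{j\le k}q_j(\cdot-z_{j,n})$. Then $r_n(\cdot+z_{j,n})\rightharpoonup0$ for $j\le k$, and

$$\|u_n\|_{H^1}^2=\sum_{j\le k}\|q_j\|_{H^1}^2+\|r_n\|_{H^1}^2+o(1).$$

If $r_n\not\to0$ in $L^{p+1}$, extract a limit $r_n(\cdot+z_{k+1,n})\rightharpoonup q_{k+1}\ne0$. The new centers must diverge from the old ones. Hence $q_{k+1}$ is also the weak limit of $u_n(\cdot+z_{k+1,n})$, and is a bound state.

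Since $\|q_j\|_{H^1}^2\ge c_pE_0$, the process stops. At that point $r_n\to0$ in $L^{p+1}$, and

$$\|r_n\|_{H^1}^2=\int\Big(f(u_n)-\sum_jf\big(q_j(\cdot-z_{j,n})\big)\Big)r_n+o(1)\to0.$$

Finally, in any decomposition, (2) gives $\|u(t_n)\|_{H^1}^2\to c_p\sum_jE_j$. By (3), $\sum_jE_j=E_\infty$. ∎

## 4. Proof of Theorem 2

The idea is as follows. The first moment of the energy beyond a hyperplane can increase appreciably before time $T$ only if a soliton lies within about $\frac12\log T$ of that hyperplane. We compare this moment, as a function of the position of the hyperplane, with a parabola. The curvature of the parabola is chosen so that no soliton is that close where the difference is largest.

Fix $\sigma\in(1,2)$ and define

$$R=\frac{\sigma E_\infty}{2m},\qquad b(y)=\frac m{2\sigma}(R-y)_+^2 .$$

The function $b$ is $C^1$, and $b'$ is Lipschitz with constant $m/\sigma$. Since $(R-y)^2\ge-4Ry$,

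$$E_\infty(-y)_+\le b(y)\qquad(y\in\mathbb R). \tag{14}$$

Write $z^1_{j,n}$ for the first coordinate of $z_{j,n}$.

**Proposition 7.** *If a decomposition satisfies $z^1_{j,n}/\log t_n\to\xi_j\in[-\infty,\infty]$ for all $j$, then*

$$\sum_jE_j(\xi_j-y)_+\le b(y)\qquad\text{for all }y\in\mathbb R.$$

*Proof.* Fix $h\in(\frac12,\frac\sigma2)$, and put $\kappa=\frac1{2h}<1$ and $K=R+2$. Choose $Y>0$ so large that

$$E_\infty(K-y)\le b(y)\qquad\text{for }y\le-Y, \tag{15}$$

and let $\mathcal I=[-Y,K]$. Below, $t\ge0$, $\ell\ge1$ and $y\in\mathcal I$ are variables, and the constants $C,C_0,C_1$ do not depend on them. We use throughout that $\vec u$ is bounded in $\mathcal H$.

**Step 1. A functional that is almost decreasing when two slabs are nearly empty.**

Let $\psi(s)=s_++\frac1{4\kappa}e^{-2\kappa|s|}$. Then $\psi\in C^2$, $0<\psi'<1$, and $\psi''=\kappa e^{-2\kappa|s|}$. Define the following functions of $x_1$:

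$$\phi=\psi(x_1-y\ell)-\psi(x_1-K\ell),\qquad w=e^{-2\kappa|x_1-y\ell|}+e^{-2\kappa|x_1-K\ell|}.$$

The functions $\phi,\phi',w$ are bounded and Lipschitz, and

$$\phi\ge0,\qquad|\phi'|\le1,\qquad|\phi''|\le w\le2,\qquad|w'|\le2\kappa w.$$

With $\Lambda=(1+\frac1{4\alpha})/(1-\kappa)$, set

$$V_\ell(t,y)=\int\phi\,\mathcal E-\frac1{2\alpha}\int\phi'u_t\partial_1u+\Lambda\int w\,(uu_t+\alpha u^2),$$

$$\Omega_{\ell,y}=\big\{x\in\mathbb R^d:\ |x_1-y\ell|<h\ell\ \text{ or }\ |x_1-K\ell|<h\ell\big\}.$$

We claim that there are $\eta>0$ and $C_1$ such that

$$\int_{\Omega_{\ell,y}}\varrho(t)\le\eta^2\quad\Longrightarrow\quad\partial_tV_\ell(t,y)\le C_1\big(\|u_t(t)\|_2^2+e^{-\ell}\big). \tag{16}$$

Apply (6), (7) and (8) with $g=\phi$, $\phi'$ and $w$ respectively. The terms $\int\phi'u_t\partial_1u$ cancel, leaving

$$\partial_tV_\ell=-2\alpha\int\phi\,u_t^2+\frac1{2\alpha}\int\phi''\Theta+\Lambda\int w\big(u_t^2-\varrho+|u|^{p+1}\big)-\Lambda\int w'u\,\partial_1u.$$

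The first term is nonpositive. Also $|\Theta|\le\frac12(u_t^2+\varrho)+F(u)$ and $|w'u\,\partial_1u|\le\kappa w\varrho$. By the choice of $\Lambda$,

$$\partial_tV_\ell\le C_0\|u_t\|_2^2+C_0\int w|u|^{p+1}-\int w\varrho. \tag{17}$$

Cut $\mathbb R^d$ into the unit slabs $\Sigma_k=\{k<x_1<k+1\}$, $k\in\mathbb Z$. On each of them, $\sup w\le e^2\inf w$ and $\|u\|_{L^{p+1}(\Sigma_k)}\le C\|u\|_{H^1(\Sigma_k)}$.

If $\Sigma_k\subset\Omega_{\ell,y}$, the hypothesis of (16) gives

$$\int_{\Sigma_k}w|u|^{p+1}\le C\eta^{p-1}\int_{\Sigma_k}w\varrho.$$

For small $\eta$, these contributions are absorbed by the last term of (17).

Every other slab contains a point where $w\le2e^{-2\kappa h\ell}=2e^{-\ell}$. Together, these slabs contribute at most $Ce^{-\ell}\|u\|_{p+1}^{p+1}\le Ce^{-\ell}$. This proves (16).

**Step 2. Limits of the rescaled functional.**

Define

$$G_\ell(t,y)=\ell^{-1}V_\ell(t,y)-b(y),\qquad\Phi_\ell(t)=\max_{y\in\mathcal I}G_\ell(t,y).$$

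Let $\theta_y(s)=(\min(s,K)-y)_+$. This function is bounded and continuous in $s\in[-\infty,\infty]$, and 1-Lipschitz in $y$. Since $|\phi-\ell\,\theta_y(x_1/\ell)|\le C$,

$$G_\ell(t,y)=\int\theta_y(x_1/\ell)\,\mathcal E(t,x)\,dx-b(y)+O(\ell^{-1}). \tag{18}$$

Take any decomposition and any sequence $\ell_n\to\infty$ such that $z^1_{j,n}/\ell_n\to\xi_j\in[-\infty,\infty]$. Let $\mathcal E_j$ be the energy density of $(q_j,0)$. Then

$$\mathcal E(t_n)-\sum_j\mathcal E_j(\cdot-z_{j,n})\to0\quad\text{in }L^1.$$

Indeed, $u_t(t_n)\to0$ in $L^2$, the energy density is Lipschitz from bounded subsets of $\mathcal H$ to $L^1$, and each $q_j$ can be approximated in $H^1$ by compactly supported functions.

By (18), dominated convergence and the Lipschitz bound in $y$,

$$G_{\ell_n}(t_n,y)\to G(y):=\sum_jE_j\theta_y(\xi_j)-b(y)\quad\text{uniformly on }\mathcal I. \tag{19}$$

The formula for $G$ makes sense for all $y\in\mathbb R$. It gives $G=0$ for $y\ge K$, and $G\le0$ for $y\le-Y$ by (15). Hence $\max_{\mathcal I}G=\max_{\mathbb R}G$.

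If some $\xi_j\ge R+1$, then $G(R)\ge E_j\ge m$. Therefore

$$\max G<m\quad\Longrightarrow\quad\xi_j<K-1\text{ for all }j,\ \text{ and }\ G=U-b, \tag{20}$$

where $U(y)=\sum_jE_j(\xi_j-y)_+$.

**Step 3. At a maximum point the slabs are nearly empty.**

We claim that there are $T_0$ and $\ell_0$ with the following property. If $t\ge T_0$, $\ell\ge\ell_0$ and $G_\ell(t,y)=\Phi_\ell(t)\le m/2$, then $\int_{\Omega_{\ell,y}}\varrho(t)\le\eta^2$.

Otherwise there are counterexamples $(t_n,\ell_n,y_n)$ with $t_n,\ell_n\to\infty$. By Theorem 1, we may pass to a subsequence along which $u$ has a decomposition, $z^1_{j,n}/\ell_n\to\xi_j$, and $y_n\to y_*$. By Step 2, $y_*$ is a global maximum point of $G$, and (20) applies.

The function $U$ is convex and piecewise affine, with a corner at each finite $\xi_j$. Since $b$ is $C^1$, the difference $U-b$ cannot have a maximum at a corner. So $y_*\ne\xi_j$ for all $j$, and $U'(y_*)=b'(y_*)$.

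Fix $j$ with $\xi_j$ finite, and let $s=\sigma\operatorname{sgn}(\xi_j-y_*)$. Then

$$\begin{aligned}E_j\big(\sigma-|\xi_j-y_*|\big)_+&\le U(y_*+s)-U(y_*)-sU'(y_*)\\&\le b(y_*+s)-b(y_*)-sb'(y_*)\le\frac{m\sigma}2.\end{aligned}$$

In the first inequality, the left side is exactly the contribution of the $j$-th summand of $U$. The other summands contribute nonnegative amounts, by convexity. The second inequality is the maximality of $y_*$, and the third is the Lipschitz bound on $b'$.

Since $E_j\ge m$, we get $|\xi_j-y_*|\ge\sigma/2>h$. By (20), also $K-\xi_j>1>h$. Thus $\operatorname{dist}(z_{j,n},\Omega_{\ell_n,y_n})\to\infty$. The same is clear when $\xi_j=-\infty$. The decomposition now gives $\int_{\Omega_{\ell_n,y_n}}\varrho(t_n)\to0$, a contradiction.

**Step 4. The maximum principle.**

Let $0<\delta\le m/2$. Fix $t_0\ge T_0$ such that $Y(E(t_0)-E_\infty)\le\delta/4$. By (18) and (14), as $\ell\to\infty$,

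$$G_\ell(t_0,y)\to E(t_0)(-y)_+-b(y)\le\delta/4$$

uniformly on $\mathcal I$. So $\Phi_\ell(t_0)\le\delta/2$ for all large $\ell$.

For fixed $\ell$, the function $G_\ell$ is $C^1$ in $t$, with derivative bounded uniformly in $(t,y)$. Hence $\Phi_\ell$ is Lipschitz. Suppose $\Phi_\ell$ is differentiable at $t>t_0$, and let $y$ be a maximum point at that time. The nonnegative function $\Phi_\ell-G_\ell(\cdot,y)$ vanishes at $t$, so $\Phi_\ell'(t)=\partial_tG_\ell(t,y)$.

For $\ell\ge\ell_0$, Step 3 and (16) therefore give

$$\Phi_\ell'(t)\le\frac{C_1}\ell\big(\|u_t(t)\|_2^2+e^{-\ell}\big)\quad\text{for almost every }t\ge t_0\text{ with }\Phi_\ell(t)\le\delta.$$

By Lemma 5, for large $\ell$,

$$\frac{C_1}\ell\int_{t_0}^{e^\ell}\big(\|u_t\|_2^2+e^{-\ell}\big)\,dt\le\frac{C_1}\ell\Big(\int_0^\infty\|u_t\|_2^2\,dt+1\Big)<\frac\delta2.$$

So there is no first time in $[t_0,e^\ell]$ at which $\Phi_\ell$ reaches $\delta$. In particular, $\Phi_\ell(e^\ell)<\delta$ for all large $\ell$. As $\delta$ is arbitrary,

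$$\limsup_{t\to\infty}\Phi_{\log t}(t)\le0.$$

Apply (19) to the decomposition in the proposition, with $\ell_n=\log t_n$. We obtain $\max G\le0$, and then (20) gives $U\le b$. ∎

**End of the proof of Theorem 2.** Put $a_n=(\log t_n)^{-1}\sum_{j\in A}E_jz_{j,n}$. Pass to a subsequence that realizes the upper limit of the first coordinate $a_n^1$, and along which all the limits $\xi_j$ exist. Proposition 7 with $y=R$ gives $\xi_j\le R$. For every $y$, it also gives

$$\limsup_na_n^1=\sum_{j\in A}E_j\xi_j\le E_Ay+b(y).$$

At $y=R-\sigma E_A/m$, the right side equals $\sigma E_A(E_\infty-E_A)/(2m)$. Now let $\sigma\downarrow1$.

Rotating or reflecting the solution does not change $m$ or $E_\infty$. Hence, for every unit vector $\nu$,

$$\limsup_n\,a_n\cdot\nu\le\frac{E_A(E_\infty-E_A)}{2m}.$$

So $(a_n)$ is bounded, and each of its limit points has norm at most the right side. This is (4).

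Taking $A=\{j\}$ gives

$$\limsup_n\frac{|z_{j,n}|}{\log t_n}\le\frac{E_\infty-E_j}{2m}\le\frac{N-1}2.$$

Thus the integral in (5) tends to zero along every decomposition. By Theorem 1, every sequence $t_n\to\infty$ contains a decomposition, so (5) holds. ∎

## 5. Proof of Theorem 3

### Part (a)

Since $p\ge3$ is odd and subcritical, either $d\le2$ or $d=p=3$. Thus $H^1\subset L^{2p}\cap L^{2p-2}$, and $B=(1-\Delta)^{-1}$ maps $L^2$ into $L^\infty$. Write $q=q_1$. By Theorem 1, $S(q)=E_\infty$.

We use the Łojasiewicz–Simon inequality in the following form [FM]. Let $S$ be real analytic on $H^1$, and let $q$ be a critical point at which $S''(q):H^1\to H^{-1}$ is Fredholm of index zero. Then there are $\vartheta\in(0,\frac12]$ and $r_0,C>0$ such that

$$|S(v)-S(q)|^{1-\vartheta}\le C\|S'(v)\|_{H^{-1}}\qquad\text{whenever }\|v-q\|_{H^1}<r_0. \tag{21}$$

Here $S$ is a continuous polynomial, and $S''(q)=1-\Delta-pq^{p-1}$ is a compact perturbation of an isomorphism. So (21) holds, with the same constants for all translates of $q$.

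Let

$$Z(t)=(S'(u),u_t)_{H^{-1}}=\int uu_t-\int f(u)Bu_t,\qquad\mathcal N(t)=\|u_t\|_2+\|S'(u)\|_{H^{-1}}.$$

We have $f(u)\in C_tL^2$ with time derivative $f'(u)u_t\in C_tL^1$, and $Bu_t\in C_tL^\infty\cap C^1_tL^2$. So $Z$ is $C^1$. Using $u_{tt}=-S'(u)-2\alpha u_t$ and the boundedness of $\vec u$,

$$Z'=\|u_t\|_2^2-\int f'(u)u_t\,Bu_t-\|S'(u)\|_{H^{-1}}^2-2\alpha Z\le C\|u_t\|_2^2-\tfrac12\|S'(u)\|_{H^{-1}}^2.$$

For small $\varepsilon>0$, the function $H=E-E_\infty+\varepsilon Z$ therefore satisfies $H'\le-c\mathcal N^2$. By Theorem 1, $\mathcal N\to0$ and $H\to0$, so $H\ge0$. If $H$ vanishes at some time, then $u$ is stationary afterwards and the conclusion is immediate. Assume $H>0$.

Suppose $t$ is so large that $\mathcal N(t)\le1$, and $u(t)$ is within $r_0$ of a translate of $q$. By (21),

$$H\le|S(u)-S(q)|+C\mathcal N^2\le C\mathcal N^{1/(1-\vartheta)}.$$

At such times,

$$\|u_t\|_2\le\mathcal N\le-C\,(H^\vartheta)'. \tag{22}$$

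Put $\tilde q_n=q(\cdot-z_{1,n})$. For large $n$, let $[t_n,T_n)$ be the maximal interval on which $\|u(t)-\tilde q_n\|_{H^1}<r_0$. By (22),

$$\sup_{[t_n,T_n)}\|u(t)-\tilde q_n\|_2\le\|u(t_n)-\tilde q_n\|_2+CH(t_n)^\vartheta\to0.$$

Moreover,

$$\|u-\tilde q_n\|_{H^1}\le\|S'(u)\|_{H^{-1}}+\|f(u)-f(\tilde q_n)\|_{H^{-1}}.$$

By (3) and (9), it follows that $\sup_{[t_n,T_n)}\|u(t)-\tilde q_n\|_{H^1}\to0$. Hence $T_n=\infty$ for large $n$.

Now (22) gives $\int_0^\infty\|u_t\|_2\,dt<\infty$, so $u(t)$ converges in $L^2$ to some $u_\infty$. Since $u=B(S'(u)+f(u))$, the convergence holds in $H^1$, by (3) and (9). Finally, $\tilde q_n\to u_\infty$ strongly and $q\ne0$. So the points $z_{1,n}$ are bounded, and $u_\infty$ is a translate of $q$.

### Part (b)

Let $q$ be a sign-changing bound state, with positive and negative parts $q_\pm$. Testing its equation against $q_\pm$ gives $\|q_\pm\|_{H^1}^2=\|q_\pm\|_{p+1}^{p+1}$. Neither part is a translate of $Q$, since $Q>0$ everywhere. Thus

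$$S(q)=S(q_+)+S(q_-)>2E_0.$$

If a sign-changing profile occurs in some decomposition, our hypotheses force $p$ to be odd and $J=1$. Part (a) then applies.

Otherwise, every decomposition consists of exactly $J=E_\infty/E_0$ translates of $\pm Q$. The number of positive profiles is the limit along $t_n$ of the bounded continuous function $\|u(t)_+\|_2^2/\|Q\|_2^2$. By Theorem 1, all limit points of this function are integers, so it converges. Hence all decompositions have the same signs $\iota_1,\dots,\iota_J$, up to order.

By Theorem 1 again,

$$\inf_{z_1,\dots,z_J}\bigg\{\Big\|u(t)-\sum_j\iota_jQ(\cdot-z_j)\Big\|_{H^1}+\sum_{i<j}\frac1{1+|z_i-z_j|}\bigg\}\to0\qquad(t\to\infty).$$

Choosing almost minimizers $z_j(t)$ and using $\|u_t\|_2\to0$ completes the proof. ∎
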